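# A Bound Below $n^{13/6}$ on the Number of Unit-Area Triangles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $n$ points in the plane span $O(n^{13/6-\eta})$ triangles of unit area, for an absolute constant $\eta>0$. The best published bound is $O(n^{20/9})$, due to Raz and Sharir.

## 1. Introduction

How many triangles of one fixed positive area can $n$ points in the plane span? The question was raised by Oppenheim in 1967 (see [EP95]). Erdős and Purdy [EP71] proved that the maximum is $\Omega(n^2\log\log n)$ and $O(n^{5/2})$. The upper bound was lowered to $O(n^{7/3})$ by Pach and Sharir [PS92], to $O(n^{44/19})$ by Dumitrescu, Sharir and Tóth [DST09], to $O(n^{9/4+\varepsilon})$ by Apfelbaum and Sharir [AS10], and to $O(n^{20/9})$ by Raz and Sharir [RS17]. Each of these improvements rests on an incidence bound of Szemerédi–Trotter type.

We prove a bound with an exponent strictly below $13/6$. Combining the surfaces of [RS17] with the proximity method of Solymosi and Zahl [SZ24] gives the exponent $13/6$. A set attaining it would contain an extremal point-line configuration. Such configurations exist, so the point-line bound cannot be sharpened to go further.

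Our main task is to show that unit-area triangles cannot produce such a configuration, and the argument is arithmetic. The product formula forces the cross-ratios on the lines to have much smaller height than the points. On the other hand, an extremal configuration can be rebuilt from these cross-ratios with little increase in height. These two conclusions are incompatible.

The idea of deducing a variance bound from the product formula comes from OpenAI's proof of the weak pinned distance theorem [OA26a]. Our result is analogous to the power saving for unit distances in [OA26b]. We use no theorem from either paper. The expected near-quadratic bound remains open, and our $\eta$ is very small.

## 2. Unit-area triangles in the plane

The notation $O^*(\cdot)$ hides a factor $C_\varepsilon n^\varepsilon$, for arbitrary $\varepsilon>0$. Put $\omega(u,u')=u_1u_2'-u_2u_1'$. After scaling, it suffices to count ordered triples $(a,b,c)$ with $\omega(b-a,c-a)=1$, which we call *triangles*. For $a\ne b$, the points $c$ satisfying this equation form the *top line* $\tau(a,b)$, and $(a,b)$ is a *base* of that line. A line has at most one base with a given first point.

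We use the Szemerédi–Trotter bound [ST83]: a point set $P$ and a line set $L$ have $O(|P|^{2/3}|L|^{2/3}+|P|+|L|)$ incidences. In particular, $O(n^2/k^3+n/k)$ lines contain $k\ge2$ or more of $n$ given points. Also, $m$ lines with $k\geq2$ points each contain $\Omega(\min\{mk,\sqrt{mk^3}\})$ points in total.

**Theorem 2.1.** *There is an absolute constant $\eta>0$ such that every set of $n$ points in the plane spans $O(n^{13/6-\eta})$ unit-area triangles.*

**Proof.** Fix a sufficiently small $\eta>0$, let $n$ be large in terms of $\eta$, and suppose that a set $S$ of $n$ points spans at least $n^{13/6-\eta}$ triangles. Constants in $O(\cdot)$ and $\Omega(\cdot)$ are absolute, including those in exponents. By Tarski's transfer principle, we may assume that the coordinates lie in a number field $K\subset\mathbb R$. Nothing below depends on its degree.

The following lemma is proved in the appendix.

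**Lemma 2.2.** *Let $E$ be a set of ordered pairs of points of $S$, each spanning a line with at most $\sqrt n$ points of $S$. If these pairs have $m$ distinct top lines, then $|E|=O^*(n^{5/4}m^{1/2})$.*

### A tight configuration

We discard triangles in several rounds, always together with their cyclic shifts.

There are $O(n^{0.1})$ lines with more than $n^{0.9}$ points, and each contains a vertex of $O(n^2)$ triangles. Discard these triangles. The lines with more than $\sqrt n$ points have $O(n)$ incidences in total, so they support a side or a top line of $O(n^2)$ triangles. Discard these as well.

For $k\le\sqrt n$, Lemma 2.2 shows that top lines with between $k$ and $2k$ points carry
$$O^*\big(k\cdot n^{5/4}(n^2/k^3)^{1/2}\big)=O^*(n^{9/4}k^{-1/2})$$
of the remaining triangles. Together with the trivial bound $O(n^2k)$, this already gives $O^*(n^{13/6})$.

Now discard the triangles having a top line with more than $n^{1/6+4\eta}$ points. Then discard those having a top line with more than $n^{1/2+6\eta}$ remaining bases. By Lemma 2.2, each step removes $O^*(n^{13/6-2\eta})$ triangles. Finally, repeatedly discard the triangles of any base lying in fewer than $n^{1/6-2\eta}$ triangles, and of any vertex lying in fewer than $n^{7/6-2\eta}$ triangles.

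There remains a family $\mathcal T$ of at least $\frac12n^{13/6-\eta}$ triangles, with vertex set $S_0$ and top lines $L_0$. It has the following properties.

- No line contains more than $n^{0.9}$ points of $S_0$.
- Each line of $L_0$ contains between $n^{1/6-2\eta}$ and $n^{1/6+4\eta}$ points of $S_0$, and has at most $n^{1/2+6\eta}$ bases in $\mathcal T$.
- $|L_0|\le n^{3/2+O(\eta)}$, and each point of $S_0$ lies on at least $n^{2/3-O(\eta)}$ lines of $L_0$.

A *flag* is a pair $(x,\ell)\in S_0\times L_0$ with $x\in\ell$. A set of flags is *balanced* if each point occurring in it has at least $n^{2/3-O(\eta)}$ of its flags, and each line occurring in it has at least $n^{1/6-O(\eta)}$. The set of all flags is balanced. Any set of $n^{5/3-O(\eta)}$ flags can be pruned to a balanced set of at least half its size.

**Lemma 2.3.** *Let $\mathcal M$ be a balanced set of flags, and let $P$ consist of at least $n^{1-\alpha}$ of its points, where $\alpha\le1/10$. Let $u\geq2$ be independent of $n$, and let $L_P$ be the set of lines having at least $u$ flags of $\mathcal M$ at points of $P$. Then at least $n^{1-\alpha/2-O(\eta)}$ points have two or more flags of $\mathcal M$ on lines of $L_P$.*

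*Proof.* There are at least $n^{5/3-\alpha-O(\eta)}$ flags at $P$, and at most $u|L_0|$ of them lie on lines outside $L_P$. Hence $|L_P|\ge n^{3/2-\alpha-O(\eta)}$. These lines have at least $|L_P|n^{1/6-O(\eta)}$ flags, and at most $n$ of those are at points with only one such flag. Apply the Szemerédi–Trotter bound to the rest. ∎

### Heights and scales

Let $v$ range over the places of $K$, with $|\cdot|_v$ extending the usual or the $p$-adic absolute value. Every sum $\sum_v$ is weighted by $[K_v:\mathbb Q_v]/[K:\mathbb Q]$. Put $\epsilon_v=1$ at archimedean places and $\epsilon_v=0$ at finite places. Then $\sum_v\epsilon_v=1$, and the product formula reads $\sum_v\log|\xi|_v=0$ for $\xi\in K^*$.

The height of a projective point is $h(\xi)=\sum_v\log\max_i|\xi_i|_v\ge0$. Lines and matrices are regarded as projective points. A number $\xi\ne0$ has height $h(1:\xi)=\frac12\sum_v|\log|\xi|_v|$. A bounded number of linear-algebra operations on objects of height at most $t\ge1$ gives objects of height $O(t)$. See [BG06, Chapter 1] for these facts.

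Call a planar set *$t$-small* if all its points have height at most $t$ in some projective coordinate system over $K$. For $x\in S_0$, let $t(x)\in\{1,2,4,\dots\}$ be least such that $x$ lies in a $t(x)$-small subset of $S_0$ with at least $n^{1-\eta_1}$ points. Here $\eta_1$ is a sufficiently large constant multiple of $\eta$.

Apply Lemma 2.3 to the set of all flags, with $u=2$. Adjoining intersection points of lines spanned by a small set multiplies its heights by $O(1)$, and replaces $\alpha$ by $\alpha/2+O(\eta)$. A bounded number of such steps gives:
$$\text{if }P\subset S_0\text{ is }t'\text{-small and }|P|\ge n^{1-O(\eta)},\text{ then }t(x)=O(t')\text{ on }P. \tag{1}$$

**Lemma 2.4.** *There are $t\ge1$, a cyclically invariant family $\mathcal T_1\subset\mathcal T$ of at least $n^{13/6-O(\eta)}$ triangles, and affine coordinates over $K$ preserving $\omega$, with the following properties. Every vertex $x$ has $h(1:x_1:x_2)=O(t)$, every base lies in at least two triangles of $\mathcal T_1$, and every triangle has a vertex with $t(x)=t$.*

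*Proof.* For each $x$, choose a set $P_x$ as in the definition of $t(x)$. A random quadruple from $S_0$ lies in $P_x$ and is in general position with probability at least $\frac12n^{-4\eta_1}$. Hence there is a family $\mathcal F$ of at most $n^{5\eta_1}$ projective frames such that each $P_x$ contains one of them, say $F(x)$. In this frame, $P_x$ has heights $O(t(x))$.

We first show that few values of $t(x)$ matter. Let $C$ be a large constant. Call $(x,\ell)$ *high* if $\ell$ has more than $|\mathcal F|$ points $y$ with $t(y)\le t(x)/C$. Two such points share a frame. If $x$ had more than $|\mathcal F|$ high flags, two of their lines would be spanned by such points with one common frame. Adding $x$ to one of the corresponding sets $P_y$ would give $t(x)=O(t(x)/C)$, which is impossible.

Let $t_\ell$ be the $(|\mathcal F|+1)$-st smallest value of $t(\cdot)$ on $\ell$. All but $|\mathcal F|(n+|L_0|)$ flags therefore satisfy $t_\ell\le t(x)<Ct_\ell$.

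Group the points by the value of $t(x)$, and let $X$ be the union of the groups of size at most $n^{1-\eta_2}$. Outside the exceptional flags, each line meets $O(1)$ groups. Applying the Szemerédi–Trotter bound to each group, and then Hölder's inequality, shows that $X$ has at most
$$O\big((n^{2-\eta_2})^{1/3}|L_0|^{2/3}\big)+n^{3/2+O(\eta)}$$
flags. For a suitable $\eta_2=O(\eta)$, it follows that $|X|\le n^{1-6\eta}$. Thus $X$ meets only $O(n^{13/6-2\eta})$ triangles.

Outside $X$, the pair $(t(x),F(x))$ takes $n^{O(\eta)}$ values. So there are sets $A_1,A_2,A_3$, on each of which this pair is constant, with at least $n^{13/6-O(\eta)}$ triangles in $A_1\times A_2\times A_3$. Let $t$ be the largest of the three values of $t(\cdot)$. Each $A_i$ is $O(t)$-small in its own frame. Prune the triangles and the sets so that every side lies in at least two triangles, and every vertex, in each of its roles, lies in at least $n^{7/6-O(\eta)}$.

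For $b\in A_2$, the map $\tau_b:a\mapsto\tau(a,b)$ is a projective isomorphism onto the dual plane. The point $b$ has at least $n^{1-O(\eta)}$ neighbors in $A_1$, so four of them are in general position. Their images are lines spanned by $A_3$. Hence $\tau_b$ has height $O(t)$ in the frames of $A_1$ and $A_3$.

For distinct $b,b'\in A_2$, the matrix $T=\tau_{b'}^{-1}\tau_b$ thus has height $O(t)$ in the frame of $A_1$. By (A.2), with the sign of $\omega$ reversed, $(3T-(\operatorname{tr}T)I)^2$ has rank one. Its kernel is the line $bb'$, and its image is the point at infinity of that line.

Since $A_2$ is not collinear, its points and the line at infinity all have height $O(t)$ in the frame of $A_1$. The same argument applies to $A_3$. Choose affine coordinates taking one of the triangles to $((0,0),(1,0),(0,1))$, and add the cyclic shifts. ∎

### A random triangle

Choose $f\ge0$ on the vertices, with $\sum f^{5/3}=1$, to maximize $Z=\sum_{\mathcal T_1}f(a)f(b)f(c)$. From now on, $(a,b,c)$ is a random triangle with probability $f(a)f(b)f(c)/Z$. Its law is cyclically invariant. By Lagrange multipliers, each vertex has law $\mu=f^{5/3}$. Maximality gives, for all $g\ge0$,
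$$\mathbb E\,g(a)g(b)g(c)\le\big(\mathbb E\,g(a)^{5/3}\big)^{9/5}.$$
Taking $g=1+\mu(U)^{-3/5}1_U$ yields
$$\Pr[a,b\in U]=O(\mu(U)^{6/5}). \tag{2}$$
In particular, in a cover of bounded multiplicity by sets of mass at most $q$, the points $a,b$ lie in a common set with probability $O(q^{1/5})$. Expanding to second order about $g=1$ yields
$$\mathbb E\,\phi(a)\phi(b)\le\tfrac13\mathbb E\,\phi(a)^2\qquad\text{whenever }\mathbb E\,\phi(a)=0. \tag{3}$$

Write $\mathsf H$ and $\mathsf I$ for entropy and mutual information in base $n$. Since $Z\ge|\mathcal T_1|n^{-9/5}$,
$$2\mathsf H(a)-\mathsf I(a;b)+\mathsf H(c\mid a,b)=\mathsf H(a,b,c)=\log_nZ+\tfrac95\mathsf H(a)\ge\tfrac{13}6-O(\eta)-\tfrac95(1-\mathsf H(a)).$$
Also $\mathsf H(a)\le1$ and $\mathsf H(c\mid a,b)\le\frac16+4\eta$. Hence
$$\mathsf I(a;b)=O(\eta),\qquad\mathsf H(c\mid a,b)\ge\tfrac16-O(\eta),\qquad\mathsf H(a,b,c)\ge\tfrac{13}6-O(\eta). \tag{4}$$

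A *random neighbor* of $c$ is obtained by resampling the triangle given $c$ and choosing one of its other two vertices uniformly. Let $W=(Y_1,\dots,Y_r)$ be independent random neighbors, also independent of $(a,b)$ given $c$. Let $c'$ be a conditionally independent copy of $c$ given $(a,b,W)$. We claim that
$$\Pr[c=c']=O((r+1)\eta). \tag{5}$$

Indeed, $\mathsf I(c;W\mid a,b)\le r\,\mathsf I(a;b)$. So the nonnegative variable $-\log_n\Pr[c\mid a,b,W]$ has mean at least $\frac16-O((r+1)\eta)$. It exceeds $\frac16+4\eta+y$ with probability at most $n^{-y}$. It is therefore below $1/12$ with probability $O((r+1)\eta)$, which proves (5).

### Equidistribution on the top lines

At a finite place, a *norm* means $\max\{e^y|u_1|_v,e^{-y}|u_2|_v\}$, where $y\in\mathbb R$ and the coordinates refer to a basis of $K_v^2$ of determinant one. At an archimedean place, it means a Hermitian norm on $\mathbb C^2$ of determinant one. We omit the index $v$ when the place is fixed.

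Every norm satisfies $|\omega(u,u')|\le\|u\|\|u'\|$. The quantity $\angle(u,u')=|\omega(u,u')|/(\|u\|\|u'\|)$ is a metric on directions, and an ultrametric at finite places.

For $j\in\mathbb R$, define a positive semidefinite kernel $k_j(x,y)=\kappa(e^{-j}\|x-y\|)$. At finite places, $\kappa=1_{[0,1]}$. At archimedean places, $\kappa(z)$ is the volume of the intersection of two balls of diameter $1$ in $\mathbb R^4$ with centers at distance $z$, divided by the volume of one ball. Thus $\kappa$ vanishes beyond $1$, and $0\le1-\kappa(z)=O(z)$.

Put $\|\nu\|_j^2=\iint k_j\,d\nu\,d\nu$. Let $\mu_{ab}$ be the conditional law of $c$ given $(a,b)$.

**Lemma 2.5.** *Choose a norm at each place, standard at almost all places. Suppose that $\mathbb E\log^+\|a\|_v\le M_v$, that $M_v\ge\epsilon_v$, and that $\sum_vM_v\le H$. Suppose also that $\sum_v\log^+\|x\|_v\le H$ for every vertex $x$. Then, with $q=\eta^{5/12}$,*
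$$\sum_v\int_{|j|\le M_v/q}\mathbb E\|\mu_{ab}-\mu\|_{v,j}^2\,dj=O(\eta^{1/12}H).$$

*Proof.* Take $r=\lceil\eta^{-1/2}\rceil$ above. At each place put
$$J=M_v/q,\qquad G(x,y)=\int_{-2J}^{2J}k_j(x,y)\,dj,\qquad\pi(x)=(\log\|x\|-2J)^+.$$
We claim that, for $c\ne c'$,
$$\begin{aligned}\log\|c-c'\|-\log\|a-b\|\le{}&G(a,b)-G(c,c')+\pi(c)+\pi(c')-\pi(a)-\pi(b)\\&+3\min\{\pi(a),\pi(b)\}+\mathrm{err}_v,\end{aligned}\tag{6}$$
where $\mathrm{err}_v\ge0$ has expectation $O(q\epsilon_v)$.

At a finite place, $\delta(x,y)=\log\|x-y\|$ satisfies
$$\delta=2J-G+(\delta-2J)^+-(-2J-\delta)^+.$$
The ultrametric inequality gives
$$\begin{aligned}(\delta(c,c')-2J)^+&\le\pi(c)+\pi(c')-\min\{\pi(c),\pi(c')\},\\(\delta(a,b)-2J)^+&\ge\pi(a)+\pi(b)-2\min\{\pi(a),\pi(b)\}.\end{aligned}$$
The area condition implies that $\|c-a\|$ and $\|c'-a\|$ are at least $1/\|a-b\|$. Hence
$$(-2J-\delta(a,b))^+\le\min\{\pi(a),\pi(b)\}+\min\{\pi(c),\pi(c')\}.$$
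These relations prove (6) with no error.

At an archimedean place they hold up to $O(1)$, which suffices on an event of probability $O(q)$. Except with probability $4q$, all four points have norm at most $e^J$. Then $\pi$ vanishes on them and $\|a-b\|\ge e^{-J}/2$. For $\delta\le J+\log2$, we have
$$\delta\le2J+\kappa_0-G+O(e^{-J}),\qquad \kappa_0=\int_{-\infty}^0(\kappa(e^y)-1)\,dy,$$
with equality when also $\delta\ge-2J$. The constant $\kappa_0$ cancels in (6), and $e^{-J}\le q$. This proves the claim.

Since $c-c'$ is a nonzero $K$-multiple of $a-b$, the left side of (6) sums to zero over the places. When $c=c'$, the right side sums to at least $-O(H/q)$. The linear terms in $\pi$ cancel in expectation. Applying (2) to the level sets of $\pi$ gives $\mathbb E\min\{\pi(a),\pi(b)\}=O(q^{1/5}M_v)$. Using (5), we obtain
$$\sum_v\mathbb E\,G(c,c')\le\sum_v\mathbb E\,G(a,b)+O(\eta^{1/12}H). \tag{7}$$

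Write $\sum_vG$ as the Gram kernel of a vector-valued function on the vertices. Subtract its mean and call the result $\psi$, so that $\mathbb E\|\psi\|^2=O(H/q)$. Put
$$V=\mathbb E\big\|\mathbb E[\psi(c)\mid a,b,W]\big\|^2,\qquad\gamma=\mathbb E\langle\psi(a),\psi(b)\rangle.$$
Then (7) says that $V\le\gamma+O(\eta^{1/12}H)$.

Let $Q$ be the self-adjoint operator on $L^2(\mu)$ that averages over a random neighbor. By (3), its eigenvalues on functions of mean zero are at most $1/3$. Let $\psi_+$ be the projection of $\psi$ to the positive eigenspaces, and put $\gamma_+=\langle\psi_+,Q\psi_+\rangle\ge\gamma$. Testing the conditional expectation against $\frac2r\sum_i\psi_+(Y_i)$ gives
$$V\ge4\gamma_+-4\|Q\psi_+\|^2-\tfrac4r\mathbb E\|\psi\|^2\ge\tfrac83\gamma_+-O(\eta^{1/12}H).$$
Thus $V=O(\eta^{1/12}H)$. By Jensen's inequality, $V$ bounds the sum in the lemma. ∎

### Ruling out separated clusters

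At each place, choose a norm minimizing $\mathbb E\log\|b-a\|$. Let $m_v$ be a large constant times $\epsilon_v+\mathbb E\log^+\|a\|_v^{\rm std}$, so that $\sum_vm_v=O(t)$.

A minimizer exists and is close to the standard norm, for the following reason. Any two side lengths of a triangle have product at least $1$. So the logarithm of the longest side is nonnegative and is at most the sum of the three logarithms. If a norm does at least as well as the standard one, some triangle therefore has sides at most $e^{O(m_v)}$ in both norms. Two of its sides form a basis of determinant one, so the norms agree within a factor $e^{O(m_v)}$. Compactness now gives a minimizer. We take the standard norm when $m_v=0$.

After enlarging the constant in $m_v$, the chosen norms satisfy $\mathbb E\log^+\|a\|_v\le m_v$. They also satisfy $\sum_v\log^+\|x\|_v=O(t)$ for every vertex.

Put $p=\eta^{1/432}$. Let $R_v$ be the least radius of a ball of mass at least $1-p$. Such a ball contains a triangle, so $2^{-\epsilon_v}\le R_v\le e^{m_v/p}$. Let $\rho_v$ be the least radius, not below $e^{-m_v/p}$, of a ball of mass at least $p$. Set
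$$D_v=\log(R_v/\rho_v)\in[0,2m_v/p].$$
At archimedean places, a covering argument in $\mathbb R^4$ gives $D_v\ge\frac14\log(1/p)-O(1)$. This exceeds any required constant when $\eta$ is small.

**Lemma 2.6.** *We have $\sum_vD_v=O(pt)$. In particular, $1=O(pt)$.*

*Proof.* We need radial test functions. At finite places let $\chi=1_{(-\infty,0]}$. At archimedean places, define $\chi(\log\|x-z\|-j)$ to be the average of the indicators of the balls of diameter $e^j$ centered within $e^j/4$ of $z$. In both cases, $\chi$ is nonincreasing, equals $1$ on $(-\infty,-2\epsilon_v]$, and vanishes on $(0,\infty)$.

For an interval $I$, put $\Phi_I(y)=\int_I(1-\chi(y-j))\,dj$. This function is nondecreasing. It vanishes below $\min I-2\epsilon_v$, equals $|I|$ above $\max I$, and has slope $1$ on $[\min I,\max I-2\epsilon_v]$. For $\nu$ of total mass zero, Cauchy–Schwarz gives
$$\Big|\int\Phi_I(\log\|x-z\|)\,d\nu(x)\Big|\le4\int_I\|\nu\|_j\,dj. \tag{8}$$

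Fix a place with $D_v>0$ and put $\lambda=D_v/10$. Let $z$ be the center of a ball of radius $\rho_v$ and mass at least $p$, and let $u(x)=\log(\|x-z\|/\rho_v)$. Then
$$\mu(u\le0)\ge p,\qquad\mu(u\ge10\lambda)\ge p.$$
By Markov's inequality, $\mu(u>U)\le p/2$ for some $U=O(m_v/p)$.

Choose a direction $\theta$ maximizing the mass of
$$\Gamma=\{x:u(x)\ge8\lambda,\ \angle(x-z,\theta)\le e^{-4\lambda}\}.$$
Define a second norm $\|\cdot\|'$ by contracting $\theta$ by the factor $e^{-\lambda}$ and expanding an orthogonal direction by $e^\lambda$. Define $u'$ and $\|\nu\|_j'$ using this norm. At places with $D_v=0$, let the two norms coincide. Put
$$\sigma(a,b)=\log\frac{\|b-a\|'}{\|b-a\|}\in[-\lambda,\lambda].$$
Minimality of the first norm gives $\mathbb E\sigma\ge0$. If $\angle(b-a,\theta)\le e^{-2\lambda}$, then $\sigma\le-\lambda+\epsilon_v$.

For a sufficiently large constant $C$, put
$$\Delta_v(a,b)=\int_{|j|\le Cm_v/p}\big(\|\mu_{ab}-\mu\|_j+\|\mu_{ab}-\mu\|_j'\big)\,dj.$$
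Call a base *good* if $\Delta_v\le p\lambda/1000$. We show that bad bases have probability $\Omega(p^{15})$. Suppose instead that their probability is a sufficiently small constant times $p^{15}$.

Apply (8) to $u$, with the intervals $[\lambda/2,\lambda]$ and $[9\lambda,9.5\lambda]$. Every good base then satisfies
$$\mu_{ab}(u\le\lambda)\ge p/2,\qquad\mu_{ab}(u\ge8\lambda)\ge p/2. \tag{9}$$
Its top line therefore passes within $e^\lambda\rho_v$ of $z$. So each point $x$ of that line with $u(x)\ge8\lambda$ satisfies $\angle(x-z,b-a)\le e^{-6\lambda}$.

Use (9) first for the base $(b,c)$ and then for $(a,b)$. With probability $\Omega(p^3)$, the base $(a,b)$ is good, $u(a)\le\lambda$, and $u(b),u(c)\ge8\lambda$. On this event, both $b-z$ and $c-z$ make angle at most $e^{-6\lambda}$ with $b-a$.

Cover the directions, with bounded multiplicity, by balls of radius $e^{-4\lambda}$ such that any two directions this close lie in a common ball. Then (2) gives $\mu(\Gamma)=\Omega(p^{15})$. Hence some triangle with a good base has $c\in\Gamma$. For that base, $\sigma\le-\lambda+\epsilon_v$.

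Next we show that $\sigma$ is nearly constant on good bases. Let $\Phi=\Phi_{[6\lambda,U+3\lambda]}$ and $F(y)=\int\Phi(u+y)\,d\mu$. The points with $10\lambda\le u\le U$ show that $F$ has slope at least $p/2$ on $[-2\lambda,2\lambda]$.

On the top line of a good base, $|u'-u-\sigma|\le\epsilon_v$ whenever $u\ge4\lambda$. This follows by comparing $x-z$ with $x-y$, where $y$ is a point of the line with $u(y)\le\lambda$. When $u<4\lambda$, the function $\Phi$ vanishes at $u'$ and at $u+\sigma\pm\epsilon_v$. Thus, on the whole line,
$$\Phi(u+\sigma-\epsilon_v)\le\Phi(u')\le\Phi(u+\sigma+\epsilon_v).$$
Integrating against $\mu_{ab}$ and using (8) for both norms gives
$$F(\sigma-\epsilon_v)-8\Delta_v\le\int\Phi(u')\,d\mu\le F(\sigma+\epsilon_v)+8\Delta_v.$$
The middle term does not depend on the base. So the values of $\sigma$ on good bases differ by at most $\lambda/10$, and all of them are at most $-\lambda/2$. This contradicts $\mathbb E\sigma\ge0$.

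We conclude that $\mathbb E\Delta_v=\Omega(p^{16}D_v)$. Apply Lemma 2.5 to both families of norms, with $M_v=2m_v/p$ and $H=O(t/p)$. Cauchy–Schwarz gives
$$\sum_v\mathbb E\Delta_v=O(\eta^{1/24}t/p)=O(p^{17}t).$$
This proves the first assertion. The second follows because the archimedean weights sum to one. ∎

### Marked flags

At each place, let $o$ be the center of a ball of radius $R=R_v$ and mass at least $1-p$. Write $\hat x=(x,1)\in K^3$ and define
$$\begin{aligned}g_v(x)&=\log^+(\|x-o\|/R),\\\|\hat x\wedge\hat y\|_v&=\max\{\|x-y\|/R,\ |\omega(x-o,y-o)|/R^2\},\\d_v(x,y)&=g_v(x)+g_v(y)-\log\|\hat x\wedge\hat y\|_v\ \ge-\epsilon_v.\end{aligned}$$
The ball contains a point of norm at most $e^{2m_v}$. Hence $\sum_vg_v(x)=O(t)$ for every vertex.

By the product formula, $\Lambda(\ell)=\sum_v\log\|\hat x\wedge\hat y\|_v$ is the same for all pairs of distinct $K$-points on $\ell$. Put
$$e(x,\ell)=\sum_vg_v(x)-\tfrac12\Lambda(\ell),\qquad\text{so that}\qquad\sum_vd_v(x,y)=e(x,\ell)+e(y,\ell).$$
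Let $s=Cp^{1/5}t\ge1$, where $C$ is a sufficiently large constant. Call a flag *marked* if $t(x)=t$ and $e(x,\ell)\le s$.

**Lemma 2.7.** *There are at least $n^{5/3-O(\eta)}$ marked flags.*

*Proof.* For $\ell=\tau(a,b)$, using the points $c$ and $c+b-a$ gives $\Lambda(\ell)=\sum_v\Lambda_v$, where
$$\Lambda_v=\log\max\{\|b-a\|/R,\ |1-\omega(a-o,b-a)|/R^2\}.$$
Put $g^*=\min\{g_v(a),g_v(b)\}$. We claim that
$$g_v(a)+g_v(b)-\Lambda_v\le3g^*+\min\{\log^+(R/\|a-b\|),\ 2\log R\}+O(\epsilon_v). \tag{10}$$
If $|g_v(a)-g_v(b)|>\epsilon_v$, the triangle inequality bounds the left side by $g^*+O(\epsilon_v)$. Otherwise, use $-\Lambda_v\le\log(R/\|a-b\|)$ together with $-\Lambda_v\le2\log R+g^*+O(\epsilon_v)$. The latter holds because $|\omega(a-o,b-a)|\le Re^{g_v(a)}\|b-a\|$.

Since $\mu(g_v>0)\le p$, inequality (2) gives $\sum_v\mathbb Eg^*=O(p^{1/5}t)$.

If $\rho_v=e^{-m_v/p}$, then $D_v\ge2\log R$. Otherwise, all balls of radius below $\rho_v$ have mass below $p$. In either case, (2) bounds the expectation of the minimum in (10) by
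$$D_v+O(\epsilon_v+p^{1/5}\log^+R).$$
Moreover, $\log R\le D_v+2m_v$. Lemma 2.6 and equality of the marginals now give $\mathbb E\,e(c,\ell)=O(p^{1/5}t)$.

On each line, at most one point has $e<-1/2$. By (5) with $r=0$, the point $c$ is this point with probability $O(\sqrt\eta)$. Also $e\ge-O(t)$ always, since the line contains two vertices. Hence $\mathbb E\,e^+=O(p^{1/5}t)$, and $e\le s$ with probability at least $0.9$.

Since $\Pr[t(c)=t]\ge1/3$, the flag $(c,\ell)$ is marked with probability at least $1/5$. The distribution has at most $n^{13/6+4\eta}$ atoms, so by (4) this event contains at least $n^{13/6-O(\eta)}$ triangles. Each flag belongs to at most $n^{1/2+6\eta}$ of them. ∎

Fix a balanced set $\mathcal M$ of at least $n^{5/3-O(\eta)}$ marked flags. Suppose that $x,y,z$ are distinct marked points on one line, and write $\hat x=\xi\hat y+\xi'\hat z$. Then $\hat x\wedge\hat z=\xi\,\hat y\wedge\hat z$, so
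$$\sum_v\big|\log|\xi|_v+g_v(y)-g_v(x)\big|=\sum_v|d_v(y,z)-d_v(x,z)|=O(s). \tag{11}$$
The same holds for $\xi'$. In particular, all cross-ratios of marked points on a line have height $O(s)$.

### Recovering the points from the marked flags

Call a set $P$ *generated* if there are points $z_1,\dots,z_N$, with $N=O(1)$ and repetitions allowed, such that each $x\in P$ has a representation $\hat x=\sum_i\xi_i(x)\hat z_i$ whose nonzero coefficients satisfy
$$\sum_v\big|\log|\xi_i(x)|_v+g_v(z_i)-g_v(x)\big|=O(s). \tag{12}$$
By (11), the marked points of one line form a generated set.

Suppose that $P,P'$ are disjoint generated sets. Consider the lines having a marked point in each of them. All marked points on these lines again form a generated set: concatenate the two lists and use (11). We iterate this operation only a bounded number of times.

**Lemma 2.8.** *Let $\beta_0=1/6$ and $\beta_{i+1}=\min\{\beta_i+1/6,(1+\beta_i)/2\}$. For each fixed $i$, any set of $n^{5/3-O(\eta)}$ marked flags has a generated set of at least $n^{\beta_i-O(\eta)}$ points among its points.*

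*Proof.* Prune the flags to a balanced set. One line gives the case $i=0$.

Assume the statement for $\beta=\beta_i$. Repeatedly remove disjoint generated sets of size $m=n^{\beta-O(\eta)}$, until these parts carry at least half the flags. There are at most $n/m$ parts.

For $u\ge2$, consider the flags whose line has at least $u$ points in the part containing the flag's point. By the Szemerédi–Trotter bound, there are $O(nm/u^2+n)$ of them. This is negligible for
$$u=\max\{2,\ n^{(\beta-2/3)/2+O(\eta)}\}.$$
So a line of $L_0$ has marked points in at least $n^{1/6-O(\eta)}/u$ parts on average. By convexity, some two distinct parts are joined by at least
$$n^{3/2-O(\eta)}\,(n^{1/6}/u)^2(m/n)^2=n^{2\beta-1/6-O(\eta)}/u^2$$
lines. Each of these lines has at least $n^{1/6-O(\eta)}$ marked points. Their union is generated, and its size is at least
$$n^{-O(\eta)}\min\{n^{2\beta}/u^2,\ n^{\beta+1/6}/u\}\ge n^{\beta_{i+1}-O(\eta)}.\qquad∎$$

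Fix a small absolute constant $\alpha_0$. Since $\beta_i\to1$, Lemma 2.8 gives a generated set $P$ of at least $n^{1-\alpha_0}$ points of $\mathcal M$. After passing to a constant fraction of $P$ and dropping unused points $z_i$, we may assume that all coefficients $\xi_i(x)$ are nonzero.

Fix $x_0\in P$ and define $\zeta(x)\in K^N$ by
$$\zeta_i(x)=\frac{\xi_i(x)\,\xi_1(x_0)}{\xi_i(x_0)\,\xi_1(x)}.$$
By (12), these numbers have height $O(s)$. The linear map $\Xi:K^N\to K^3$ with columns $\xi_i(x_0)\hat z_i$ takes $\zeta(x)$ to a nonzero multiple of $\hat x$.

For distinct $x,y,z\in P$ marked on one line, the kernel of $\Xi$ contains a vector $\zeta(x)-\xi''\zeta(y)-\xi'''\zeta(z)$. By (11) and (12), its coefficients $\xi'',\xi'''$ have height $O(s)$. Take the quotient of $K^N$ by the span of all these vectors. At most $N$ of them suffice to span it, so the quotient has coordinates in which the images of all $\zeta(x)$ have height $O(s)$.

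We have thus lifted $P$ injectively to a projective space of bounded dimension, keeping the marked points on each line collinear. We now show that a large part of the lift is planar.

Keep the lines with at least $n^{1/6-2\alpha_0}$ marked points in $P$. They have at least $n^{5/3-O(\alpha_0)}$ incidences with $P$. Map the lift generically to $\mathbb R^3$ by a projective linear map, preserving the independence of any four or fewer points.

The Guth–Katz theorem [GK15], in the form stated in [SS15], says that $n$ points and $m$ lines in $\mathbb R^3$, with at most $m'$ lines in any plane, have
$$O\big(n^{1/2}m^{3/4}+n^{2/3}m^{1/3}m'^{\,1/3}+n+m\big)$$
incidences. Here $m\le n^{3/2+O(\eta)}$, so the first term is at most $n^{13/8+O(\eta)}$. Since $13/8<5/3$, some plane contains at least $n^{3/2-O(\alpha_0)}$ of the lines. By the Szemerédi–Trotter bound, it contains at least $n^{1-O(\alpha_0)}\ge n^{0.99}$ of the points.

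These points are coplanar in the lift, and their original positions are not collinear. So $\Xi$ induces an isomorphism from their plane to the original plane. Using three of their lifts as a basis shows that they form an $O(s)$-small set.

It remains to enlarge this set without increasing its heights too much.

**Lemma 2.9.** *Suppose that $u\ge3$ marked points of a line have height at most $t'$ in some projective coordinate system. Then all its marked points have height at most $\frac u{u-2}t'+O(u^2s)$ in that system.*

*Proof.* By (11), the marked points have the form $Aw$, where $A$ is a $3\times2$ matrix of rank two and $w\in\mathbb P^1(K)$ has height $O(s)$. Thus $h(Aw)\le h(A)+O(s)$.

Let $w_1,\dots,w_u$ represent the given points. Using maximum norms at each place, put
$$\nu_i=\log\frac{\|Aw_i\|}{\|w_i\|},\qquad\delta=\sum_{i<j}\log^+\frac{\|w_i\|\|w_j\|}{|\omega(w_i,w_j)|}.$$
The product formula gives $\sum_v\delta=O(u^2s)$.

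Any two of the $w_i$ form a basis. So all but possibly the smallest $\nu_i$ are at least $\log\|A\|-\delta-O(\epsilon_v)$. The smallest is at least $\log\|\wedge^2A\|-\log\|A\|-O(\epsilon_v)$. Summing over $i$ and $v$, and using $h(\wedge^2A)\ge0$, gives $ut'\ge(u-2)h(A)-O(u^3s)$. ∎

Take $u=\lceil\log_2(1/\eta)\rceil+2$. Starting with the $O(s)$-small set just found, apply Lemmas 2.3 and 2.9 together $u-2$ times. Each step replaces $\alpha$ by $\alpha/2+O(\eta)$. Since $(u/(u-2))^{u-2}\le e^2$, we obtain an $O(u^3s)$-small set of at least $n^{1-O(\eta)}$ points of $\mathcal M$.

All these points have $t(x)=t$. By (1),
$$t=O(u^3s)=O\big(\eta^{1/2160}\log^3(1/\eta)\big)\cdot t.$$
The implied constant is absolute, so this is false for sufficiently small $\eta$. This proves Theorem 2.1. ∎

### Discussion

The proof uses the value $13/6$ in two ways. Near this exponent, the bases form a nearly dense graph, which allows us to condition on many neighbors in Lemma 2.5. The top lines are also nearly extremal for the Szemerédi–Trotter bound, which allows us to recover the points from the marked flags. Neither property is guaranteed at smaller exponents, so a near-quadratic bound would need a substitute for both. The constant $\eta$ is effective, but we have not tried to compute it.

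## Appendix A. Bases with a common top line

This appendix proves Lemma 2.2. The surfaces below are those of [RS17], and the restriction to nearby pairs follows [SZ24].

For distinct points $p,q$, put $m(u)=\omega(q-p,u-p)$. Then $\tau(p,u)=\tau(q,u')$ exactly when $u\ne p$ and
$$(1+m(u))(u'-q)=u-p. \tag{A.1}$$
This equation defines a smooth irreducible surface $\Sigma_{pq}\subset\mathbb C^4$ of bounded degree. It is the graph of the projective map $T_{pq}=I+N$, where
$$N\hat u=(q-p,0)+m(u)\hat q,\qquad N^2\hat u=m(u)(q-p,0),\qquad N^3=0. \tag{A.2}$$
Call an incidence of $(u,u')$ with $\Sigma_{pq}$ *proper* if $m(u)\ne0$, that is, if the four points are not collinear.

**Lemma A.1.** *If $(p,q)\ne(p',q')$, then a point properly incident to $\Sigma_{pq}$ cannot be a non-isolated point of $\Sigma_{pq}\cap\Sigma_{p'q'}$.*

*Proof.* Otherwise, $T_{pq}\hat u=\kappa T_{p'q'}\hat u$ along a complex line through the given $u$, for some constant $\kappa\ne0$. Put $z=q-p$, $z'=q'-p'$, $b=p'-p$ and $d=q'-q$, and let $m'$ be the function associated with $(p',q')$. Along that line,
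$$1+m=\kappa(1+m'),\qquad(u-p)-\kappa(u-p')=(1+m)d.$$

If $\kappa=1$, then $b=(1+m)d$, so $d\ne0$. Hence $m=m'$ is constant on the line, and it is nonzero by properness. The line is parallel to both $z$ and $z'$. Since $z'-z=d-b=-md$, the vectors $d$ and $b$ are also parallel to $z$. Then $m'(u)-m(u)=\omega(z'-z,u-p)\ne0$, a contradiction.

If $\kappa\ne1$, the line is $u=(p-\kappa p'+yd)/(1-\kappa)$, with $y=1+m=\kappa(1+m')$. Comparing coefficients of $y$ and constant terms gives
$$\omega(z,d)=\omega(z',b)=1-\kappa,\qquad\omega(z,b)=\omega(z',d)=(1-\kappa)/\kappa.$$
But $d-b=z'-z$ implies $\omega(z,d-b)=\omega(z',d-b)$. This forces $\kappa=1$, again a contradiction. ∎

A projective map of the plane has at most three isolated fixed points. So two surfaces share at most three properly incident points. Interchanging $(p,q)$ with $(u,u')$ merely reverses the sign of $\omega$. Thus two points are also properly incident to at most three common surfaces.

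**Lemma A.2.** *For every $\varepsilon>0$, any $M$ real points and $N$ of these surfaces have $O_\varepsilon(M^{2/3+\varepsilon}N^{2/3}+M+N)$ proper incidences.*

*Proof.* We use the constant-degree induction of Solymosi and Tao [SoT12], with Lemma A.1 replacing their transversality assumption.

The Kővári–Sós–Turán bound handles $M>N^2$ and $N>M^2$. Otherwise, $M+N=O(M^{2/3}N^{2/3})$. Take a square-free partitioning polynomial [GK15] of degree $O(D)$, where $D$ is a large constant. It gives $O(D^4)$ cells with $O(M/D^4)$ points each, and each surface meets $O(D^2)$ cells [SoT12].

By induction on $M$ and Hölder's inequality, the leading terms of the cells sum to $O(D^{-4\varepsilon})$ times the leading term of the desired bound. It therefore suffices to show that the complex zero set $X$ contributes $O_D(M^{2/3}N^{2/3}+M+N)$.

Two surfaces contained in $X$ and passing through a regular point of $X$ intersect in positive dimension there. By Lemma A.1, contained surfaces thus have at most $M$ proper incidences at regular points. The singular locus of $X$ contains $O_D(1)$ surfaces, which contribute $O_D(M)$.

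Every other incidence lies on the intersection of its surface with $X$ or with the singular locus, and this intersection has dimension at most one and bounded degree. Isolated points of these intersections contribute $O_D(N)$. By Lemma A.1, a curve component carrying a proper incidence belongs to only one surface.

Project the real parts of these curves generically to the plane. Any two points are properly incident to $O_D(1)$ common curves, and any two curves meet in $O_D(1)$ points. The proof of the Pach–Sharir bound [PS98] applies to this subgraph of the incidence graph and gives the required estimate. ∎

**Lemma A.3.** *For $1\le D\le\sqrt n$, the set $S$ can be split into parts of size $O(n/D^2)$ such that the bases of any one line fall into $O(D^2)$ ordered pairs of parts.*

*Proof.* Take a planar partitioning polynomial $f$ of degree $O(D)$. In generic coordinates, the singular points and the points of vertical tangency split its zero set into $O(D^2)$ arcs and vertices. Insert $O(D^2)$ further vertices so that each arc contains $O(n/D^2)$ points of $S$. The cells, arcs and vertices define the parts.

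The bases of a line $\ell$ lie on the graph of a homeomorphism $\phi$ of $\mathbb R^2\setminus\ell$. In suitable affine coordinates, $\phi(x,y)=(x\pm1/y,y)$. The union of $\ell$, $Z(f)$ and $\phi^{-1}(Z(f))$ lies in a curve of degree $O(D)$.

Decompose the plane by this curve, adding the earlier vertices and their preimages. There are $O(D^2)$ connected faces. Each face off $\ell$ lies in a single face of the first decomposition, and so does its image. ∎

**Proof of Lemma 2.2.** Up to a logarithmic factor, we may assume that each pair in $E$ spans a line with between $j$ and $2j$ points of $S$. The Szemerédi–Trotter bound gives $|E|=O(n^2/j)$.

Let $C$ be a large constant. If $|E|\le Cjm$, then $|E|^2=O(n^2m)$, which suffices. Otherwise, apply Lemma A.3 with $D^2=|E|/(Cjm)\le n$.

By Cauchy–Schwarz, there are at least $4j|E|$ ordered pairs $((a,b),(a',b'))\in E^2$ with a common top line, with $a,a'$ in one part and $b,b'$ in one part. At most $2j|E|$ of them have $a'$ on the line $ab$. The others are proper incidences between $O(n^2/D^2)$ points $(b,b')$ and $O(n^2/D^2)$ surfaces $\Sigma_{aa'}$. Lemma A.2 gives
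$$j|E|=O^*\big((n^2jm/|E|)^{4/3}\big).$$
Using $j=O(n^2/|E|)$, we obtain $|E|^{8/3}=O^*(n^{10/3}m^{4/3})$, as claimed. ∎
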